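\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\C{\mathbb C} \def\Z{\mathbb Z} \def\R{\mathbb R} \def\N{\mathbb N}
\def\E{\mathbb E} \def\K{\mathbb K} \def\cO{\mathcal O}
\def\ff{\mathbf f} \def\hf{\widehat{\mathbf f}} \def\bb{\mathbf b}
\def\sS{\mathsf S} \def\cM{\mathcal M} \def\cD{\mathcal D}
\def\cX{\mathcal X} \def\cY{\mathcal Y}
\DeclareMathOperator{\wt}{wt} \DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Pol}{Pol} \DeclareMathOperator{\Hom}{Hom}
\def\inn{{\rm in}} \def\out{{\rm out}}

\title{Residual finiteness of Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent
We prove that every Artin group is residually finite, and that each of its parabolic subgroups is an intersection of subgroups of finite index.
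\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S$ is a finite set and $(m_{s,t})_{s,t\in S}$ is a \emph{Coxeter matrix}: it is symmetric, its diagonal entries are $1$, and its other entries lie in $\{2,3,\dots,\infty\}$.
It is encoded by the \emph{Coxeter graph} $\Gamma$, which has vertex set $S$ and an edge labelled $m_{s,t}$ whenever $m_{s,t}\ge 3$.
We call $\Gamma$ \emph{simply laced} if all its labels are $3$.
The \emph{Artin group} of $\Gamma$ is
\[
A=\big\langle \sigma_s,\ s\in S\ \big|\ \underbrace{\sigma_s\sigma_t\sigma_s\cdots}_{m_{s,t}}=\underbrace{\sigma_t\sigma_s\sigma_t\cdots}_{m_{s,t}}\ \text{ whenever } s\ne t,\ m_{s,t}\neq\infty\big\rangle .
\]
The monoid with this presentation is denoted by $A^+$.
Adding the relations $\sigma_s^2=1$ gives the \emph{Coxeter group} $W$, in which the image of $\sigma_s$ is written $s$.
A subset $X\subset S$ generates subgroups $A_X$ and $W_X$, and the conjugates of the $A_X$ are the \emph{parabolic subgroups} of $A$.
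We call $X$ \emph{spherical} if $W_X$ is finite.

A subgroup of a group is \emph{separable} if it is an intersection of subgroups of finite index, and the group is \emph{residually finite} if its trivial subgroup is separable.
Finitely generated linear groups are residually finite \cite{Malcev}, and Coxeter groups are linear \cite{Bourb}.
This gives the following classical result.

\begin{theorem}[Tits, Malcev]
Every Coxeter group is residually finite.
\end{theorem}

For Artin groups the corresponding statement has been known only for particular families.
The braid groups are linear by the work of Bigelow \cite{Bigel} and Krammer \cite{Kramm}, and so are all Artin groups of spherical type \cite{CohWal,Digne}.
Residual finiteness is also known for right-angled Artin groups and, more generally, even Artin groups of FC type \cite{BMP}, for certain amalgams \cite{BJP}, and for many $2$-dimensional Artin groups \cite{Janki}.
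The general case is recorded as open in \cite{ELM}, for instance.
Paris \cite{Paris} extended Krammer's representation to all Coxeter graphs and showed that it is faithful on $A^+$, but outside spherical type its dimension is infinite.
The recent proofs of the $K(\pi,1)$ conjecture \cite{OA1} and of the parabolic intersection conjecture \cite{OA2} concern all Artin groups, but these results say nothing about finite quotients.

Our main result removes all restrictions on $\Gamma$.

\begin{theorem}\label{main}
Every Artin group is residually finite.
\end{theorem}

By Malcev's theorem, it follows from the next statement.

\begin{theorem}\label{reps}
Every Artin group $A$ has a sequence of finite dimensional representations $\rho_1,\rho_2,\dots$ over the field $\C(v)$ such that $\bigcap_d\ker\rho_d=\{1\}$.
\end{theorem}

Since the class of all Artin groups is closed under doubling along a standard parabolic subgroup, Theorem \ref{main} also gives information on subgroups.

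\begin{corollary}\label{cor}
Let $A$ be an Artin group.
Every parabolic subgroup of $A$ is separable, $A$ is Hopfian, and ${\rm Aut}(A)$ is residually finite.
\end{corollary}

Charney and Paris \cite{ChaPar} proved that $A_X$ is convex in $A$, so membership in $A_X$ can be read from any geodesic word.
By Corollary \ref{cor} it can also be read in finite quotients.
In particular, enumerating finite quotients alongside the consequences of the relations solves both this membership problem and the word problem.

The representations $\rho_d$ are explicit.
We map $A$ to a simply laced Artin group, which acts by Lusztig's operators on every integrable module over the corresponding quantum group.
Outside finite and affine type, nontrivial integrable modules have infinite dimension.
However, the vertex representation of Frenkel and Jing \cite{FreJin,Jing} is a sum of integrable modules whose \emph{zero weight spaces} have finite dimension, and the $\rho_d$ are the actions on these spaces.
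Braid group actions on Fock spaces were studied from another point of view by Cautis, Licata and Sussan \cite{CLS}.
The point of this paper is that the $\rho_d$ together lose no information.
We do not know whether one of them is faithful, so linearity is not settled here.

One step of the proof, Proposition \ref{connected}, owes its strategy to \cite{OA1}.
The idea of measuring a spherical coset by the harmonic extension of its highest layer, and of controlling this quantity by convex combinations of dimension vectors of submodules, comes from that paper.
We need it for crystals instead of complexes, and we give a complete argument which uses no result of \cite{OA1} or \cite{OA2}.

\section{The proof}

We first describe the mechanism for the braid group on three strands.
This paragraph is only a guide and is not used later.
Take one copy, or \emph{layer}, of the ring $\C[x_1,x_2,x_{12},x_{21}]/(x_1x_2-x_{12}-x_{21})$ for each $k\in\Z$, and write $y[k]$ for the $k$-th copy of $y$.
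The braid group acts on the tensor product of the layers: $\sigma_1$ sends $x_1[k]$, $x_2[k]$, $x_{12}[k]$ to $x_1[k+1]$, $x_{21}[k]$, $x_2[k]$, and $\sigma_2$ acts symmetrically.
For example,
\[
\sigma_1^2(x_2[0])=x_1[1]\,x_{21}[0]-x_2[0].
\]
The term of highest degree is a product of elements of single layers.
This is a general fact (Lemma \ref{leading}), and these leading terms determine the braid (Corollary \ref{faithful}).
Such a product does not vanish when layers of equal parity are identified.
After this identification we obtain a classical limit of Lusztig's action on the quantum group (Lemma \ref{limit}), and this limit is seen by the $\rho_d$ (Lemma \ref{vertex}).

We now fix an arbitrary Coxeter graph $\Gamma$.
For $w\in W$ we denote by $\sigma_w\in A^+$ the lift of a reduced word for $w$.
We give $\R^S=\bigoplus_s\R\alpha_s$ the form $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{s,t})$ and the usual action of $W$.
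A subset $X$ is spherical if and only if the form is positive definite on the span of the $\alpha_s$, $s\in X$ \cite{Bourb}.
In that case every coset $A_Xz$ is a lattice for the order defined by $u\le au$, $a\in A_X^+$ \cite{BriSai,Delig,Lek}.

\medskip
{\bf Unfolding.}
The following construction is a variant of those in \cite{Paris,HenLic}.
For a pair $e=\{s,t\}$ of distinct elements of $S$, let $\Omega_e$ be a path with $m_{s,t}-1$ vertices if $m_{s,t}\ne\infty$, and a cycle of length $4$ otherwise.
Its adjacency matrix has a positive eigenvector $\kappa_e$ with eigenvalue $2\cos(\pi/m_{s,t})$.
Let $\Omega$ be the product of the vertex sets of the $\Omega_e$.
Set $J=S\times\Omega$, $J_s=\{s\}\times\Omega$ and $J_X=X\times\Omega$.
Join $(s,\omega)$ to $(t,\omega')$ if $s\ne t$ and $\omega,\omega'$ are adjacent in the coordinate $\{s,t\}$ and equal in all others.

We enlarge this graph for convenience.
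Add a vertex $o$ joined to all of $J$, and then attach $r$ new leaves to each vertex of $J\cup\{o\}$.
Call the resulting connected simply laced graph $\widetilde\Gamma$, its vertex set $I$, and its Artin and Coxeter groups $\widetilde A$ and $\widetilde W$.
We write $i\sim j$ for adjacency.
Let $Q=\bigoplus_{i\in I}\Z\alpha_i$ be the root lattice, with $(\alpha_i,\alpha_i)=2$.
The form on $Q$ is degenerate only if $r/2$ is an eigenvalue of the Cartan matrix of $J\cup\{o\}$, and we choose $r$ so that it is nondegenerate.

\begin{lemma}\label{unfold}
The rule $\sigma_s\mapsto\prod_{i\in J_s}\sigma_i$ defines homomorphisms $\varphi:A^+\to\widetilde A^+$ and $\varphi:A\to\widetilde A$.
If $a\in A^+$ and $\sigma_i$ right-divides $\varphi(a)$ for some $i\in J_s$, then $\sigma_s$ right-divides $a$.
\end{lemma}

\begin{proof}
For $i=(s,\omega)\in J$ set $\kappa_i=\prod_e\kappa_e(\omega_e)$, and define a linear map by $\pr(\alpha_i)=\kappa_i\alpha_s$.
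Let $\tilde s\in\widetilde W$ be the product of the commuting reflections indexed by $J_s$.
For $j\in J_t$ with $t\ne s$ we have $\sum_{i\in J_s,\,i\sim j}\kappa_i=2\cos(\pi/m_{s,t})\kappa_j$.
Hence $\pr\circ\,\tilde s=s\circ\pr$.
So, for $i\in J_s$, the roots $\tilde s_1\cdots\tilde s_k\alpha_i$ and $s_1\cdots s_k\alpha_s$ have the same sign.
It follows that reduced words unfold to reduced words, and that a left or right descent set $X$ unfolds to the descent set $J_X$.
In particular both alternating words of length $m_{s,t}\neq\infty$ unfold to reduced words for the longest element of $\widetilde W_{J_s\cup J_t}$, so $\varphi$ is well defined.

In any Artin monoid, an element $a\ne1$ has a normal form $\sigma_{w_1}\cdots\sigma_{w_r}$, characterized by the conditions that $w_k\neq 1$ and that each right descent of $w_k$ is a left descent of $w_{k+1}$.
The generators which right-divide $a$ are given by the right descents of $w_r$ \cite{Michel}.
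By the above, $\varphi$ preserves normal forms, and the last assertion follows.
\end{proof}

From now on, whenever $\widetilde A$ acts on a set by operators $T_i$, we write $T_g$ for the action of $\varphi(g)$, $g\in A$.

\medskip
{\bf The representations.}
Set $q=v^2$ and $[n]_q=(q^n-q^{-n})/(q-q^{-1})$.
Let $U$ be the quantum group of $\widetilde\Gamma$ over $\C(v)$, with generators $E_i,F_i,K_i^{\pm1}$, $i\in I$.
Lusztig's operators $T_i=T'_{i,-1}$ define actions of $\widetilde A$ on $U$, by automorphisms, and on every integrable $U$-module, and they satisfy $T_i(ux)=T_i(u)T_i(x)$ \cite[37.1.2, 39.4.3]{Lusz1}.
They preserve the zero weight space of the module.

Let $V^0$ be the polynomial ring over $\C(v)$ in variables $a_i(-n)$ of degree $n$, for $i\in I$ and $n\ge1$.
Let $a_i(n)$ be the derivation sending $a_j(-m)$ to $\delta_{m,n}[n(\alpha_i,\alpha_j)]_q[n]_q/n$.
Let $V=\bigoplus_{\mu\in Q}V^0e^\mu$ be the tensor product of $V^0$ with the twisted group algebra of $Q$, in which $e^{\alpha_i}e^{\alpha_j}=(-1)^{(\alpha_i,\alpha_j)}e^{\alpha_j}e^{\alpha_i}$ and $e^{-\alpha_i}=(e^{\alpha_i})^{-1}$.
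On $V^0e^\mu$ set
\[
\Theta_i^\pm(\zeta)=\exp\Big(\pm\sum_{n\ge1}\frac{v^{\mp n}a_i(-n)}{[n]_q}\zeta^n\Big)\exp\Big(\mp\sum_{n\ge1}\frac{v^{\mp n}a_i(n)}{[n]_q}\zeta^{-n}\Big)e^{\pm\alpha_i}\zeta^{\pm(\alpha_i,\mu)} .
\]

\begin{theorem}[Frenkel, Jing \cite{FreJin}, Jing \cite{Jing}]
The space $V$ is a $U$-module, where $E_i$ and $F_i$ act as the coefficients of $\zeta^{-1}$ in $\Theta_i^+(\zeta)$ and $\Theta_i^-(\zeta)$, and $K_i$ acts on $V^0e^\mu$ by $q^{(\alpha_i,\mu)}$.
\end{theorem}

For homogeneous $x\in V^0$, the action preserves the quantity $\deg x+(\mu,\mu)/2$ attached to $xe^\mu$.
Since $(\mu+n\alpha_i,\mu+n\alpha_i)\to\infty$ as $|n|\to\infty$, the module $V$ is integrable.
Moreover the $T_i$ preserve the degree $d$ part $V^0_d$ of the zero weight space $V^0$, and $V_d^0$ has finite dimension.
We define
\[
\rho_d:A\to{\rm GL}(V^0_d),\qquad\rho_d(g)=T_g .
\]

Set $\cM=U/\sum_iU(K_i-1)$.
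This is a left $U$-module on which the $T_i$ act, and multiplication identifies it with $U^-\otimes U^+$.
Let $\cO$ be the local ring of $\C[v]$ at $v=1$.

\begin{lemma}\label{vertex}
An element of $U$ which annihilates $V^0$ is zero in $\cM$.
\end{lemma}

\begin{proof}
The $K_i-1$ annihilate $V^0$, so suppose that some nonzero $u\in U^-U^+$ annihilates $V^0$.
Let $\mathfrak g=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n^+$ be the Kac--Moody algebra of $\widetilde\Gamma$.
The $\cO$-algebras $U^+_\cO$ and $U^-_\cO$ generated by the $E_i$ and by the $F_i$ specialize at $v=1$ to $U(\mathfrak n^+)$ and $U(\mathfrak n^-)$ \cite[33.1.3]{Lusz1}.
After rescaling, $u$ lies in $U^-_\cO U^+_\cO$ and has a nonzero specialization $u_1\in U(\mathfrak n^-)\otimes U(\mathfrak n^+)$.
The formulas defining $V$ have coefficients in $\cO$.
At $v=1$ they give the lattice vertex algebra $V_Q$, on which $E_i,F_i$ act as the zero modes of $e^{\pm\alpha_i}$, hence as derivations.
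The element $u_1$ annihilates the zero weight space of $V_Q$.

The map
\[
V_Q\otimes V_Q\to V_Q((\zeta)),\qquad x\otimes y\mapsto Y(x,\zeta)y,
\]
commutes with $\mathfrak g$.
It is injective by a standard argument (compare \cite{Li}), which we recall.
If $\sum_k Y(x_k,\zeta)y_k=0$, then locality gives $(\zeta-\zeta')^m\sum_k Y(x_k,\zeta)Y(c,\zeta')y_k=0$ for every $c$ and all large $m$.
The factor $(\zeta-\zeta')^m$ can be cancelled in $V_Q((\zeta))((\zeta'))$.
So the kernel is stable under all modes acting on the second factor.
As $Q$ is nondegenerate, $V_Q$ is a simple module over its modes \cite{LepLi}.
It has countable dimension, so its endomorphisms are scalars.
Thus the kernel has the form $V'\otimes V_Q$, and taking $y=1$ shows that $V'=0$.

For $\lambda\in Q$ the coefficients of $Y(e^\lambda,\zeta)e^{-\lambda}$ have weight zero, so $u_1(e^\lambda\otimes e^{-\lambda})=0$.
By nondegeneracy we may choose $\lambda$ with all $(\lambda,\alpha_i)$ larger than the degree of $u_1$.
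Then $e^\lambda$ is a highest weight vector and $e^{-\lambda}$ is a lowest weight vector.
By \cite[Corollary 10.4]{Kac}, the maps $y\mapsto ye^\lambda$ on $U(\mathfrak n^-)$ and $y\mapsto ye^{-\lambda}$ on $U(\mathfrak n^+)$ are injective up to that degree.
Let $\sum_k y_k^-\otimes y_k^+$ be the part of $u_1$ of highest degree in the second factor.
The corresponding part of $u_1(e^\lambda\otimes e^{-\lambda})$ is $\sum_k y_k^-e^\lambda\otimes y_k^+e^{-\lambda}\neq0$, a contradiction.
\end{proof}

\medskip
{\bf Layers.}
Let $\ff\cong U^\pm$ be the $\C(v)$-algebra generated by elements $x_i$ of weight $\alpha_i$ and degree $1$, subject to the quantum Serre relations.
The \emph{bar involution} is the $\C$-linear anti-automorphism which fixes the $x_i$ and inverts $v$.
For homogeneous $x,y$, and for $i\sim j$, set
\[
x\circ y=v^{-(\wt x,\wt y)}xy,\qquad x_{ij}=\frac{v\,x_ix_j-v^{-1}x_jx_i}{q-q^{-1}} .
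\]
Let $\ff'_i$ be the subalgebra generated by the $x_j$, $j\ne i$, and the $x_{ij}$, $j\sim i$.
Define $\ff''_i$ in the same way with $x_{ji}$ in place of $x_{ij}$.
Embed $\ff$ in $U$ in two ways:
\[
\iota_+(x_i)=e_i:=v^{-1}(q-q^{-1})E_i,\qquad\iota_-(x_i)=f_i:=v(q^{-1}-q)F_i .
\]
With this normalization, the formulas of \cite[37.1.3]{Lusz1} read
\begin{equation}\label{lusztig}
T_i(e_i)=q^{-1}K_i^{-1}f_i,\qquad T_i(f_i)=q\,e_iK_i,\qquad T_i(\iota_\pm y)=\iota_\pm(\tau_iy)\quad(y\in\ff_i').
\end{equation}
Here $\tau_i:\ff'_i\to\ff''_i$ is the algebra isomorphism with $x_j\mapsto x_{ji}$ and $x_{ij}\mapsto x_j$ for $j\sim i$, which fixes the remaining $x_j$.

Let $\{G(b)\mid b\in B\}$ be the dual canonical basis of $\ff$, normalized so that it contains the $x_i$ and its elements are bar invariant.
We need the following standard properties \cite{Kashi,Lusz2,Saito}; see also \cite{Kimura}.
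\begin{itemize}
\item[(B1)]
The $G(b)$ are homogeneous.
Their $\cO$-span $\ff_\cO$ is a subalgebra, stable under the two skew derivations attached to each $i$.
Its specialization $R=\ff_\cO/(v-1)\ff_\cO$ is the graded dual of $U(\mathfrak n^+)$, which is a commutative integral domain.
In particular $\ff$ has no zero divisors.
\item[(B2)]
There are subsets $B'_i,B''_i\subset B$ indexing bases of $\ff'_i,\ff''_i$, and a bijection $\tau_i:B'_i\to B''_i$ (Saito's reflection) such that $\tau_iG(b)=G(\tau_ib)$.
\item[(B3)]
The crystal operators give bijections $\N\times B'_i\to B$ and $B''_i\times\N\to B$, written $\langle n,b\rangle_i$ and $\langle b,n\rangle_i$.
The elements $x_i^n\circ G(b)$, $b\in B_i'$, form a $\Z[v]$-basis of $\bigoplus_{b\in B}\Z[v]G(b)$, and so do the elements $G(b)\circ x_i^n$, $b\in B_i''$.
Modulo $v$ they are equal to $G(\langle n,b\rangle_i)$ and $G(\langle b,n\rangle_i)$ respectively.
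\end{itemize}

The \emph{bosonic extension} $\hf$ is the algebra generated by copies $\ff[k]$ of $\ff$, $k\in\Z$, subject to
\begin{equation}\label{boson}
x_i[k]\,x_j[l]=q^{(-1)^{l-k+1}(\alpha_i,\alpha_j)}x_j[l]\,x_i[k]+\delta_{i,j}\delta_{l,k+1}(1-q^2)\qquad(k<l).
\end{equation}

\begin{theorem}[Kashiwara, Kim, Oh, Park \cite{KKOP1,KKOP2}]
Multiplication in decreasing order of $k$ is a linear isomorphism from the restricted tensor product $\bigotimes_k\ff[k]$ onto $\hf$.
The group $\widetilde A$ acts on $\hf$ by algebra automorphisms, with $T_i(x_i[k])=x_i[k+1]$ and $T_i(y[k])=(\tau_iy)[k]$ for $y\in\ff'_i$.
\end{theorem}

Give $x_i[k]$ the weight $(-1)^k\alpha_i$, and extend $\circ$ and the bar involution to $\hf$ by the same rules as before.
The automorphism $T_i$ acts on weights by a reflection, so it preserves $\circ$.
It commutes with the bar involution, because $x_{ji}$ is bar invariant, and it commutes with the shift $y[k]\mapsto y[k+1]$.

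Let $\widehat B$ be the set of sequences $\bb=(b_k)_{k\in\Z}$ in $B$ with almost all $b_k$ \emph{trivial}, meaning $G(b_k)=1$.
We call $b_k$ the $k$-th \emph{layer} of $\bb$.
The elements
\[
P(\bb)=\cdots\circ G(b_1)[1]\circ G(b_0)[0]\circ G(b_{-1})[-1]\circ\cdots
\]
form a basis of $\hf$.
Set $|\bb|=\sum_k\deg G(b_k)$.
By \eqref{boson}, the $P(\bb)$ with $|\bb|\le r$ span the space of elements of degree at most $r$ in the generators.
Also by \eqref{boson}, homogeneous elements of distinct layers commute for $\circ$ up to terms of lower degree.
Hence $\overline{P(\bb)}-P(\bb)$ has degree less than $|\bb|$.

Define a permutation $T_i$ of $\widehat B$ by
\begin{equation}\label{crystal}
(T_i\bb)_k=\langle\tau_ib'_k,\,n_{k-1}\rangle_i,\qquad\text{where } b_k=\langle n_k,b'_k\rangle_i .
\end{equation}
It changes only the coefficient of $\alpha_i$ in the weight of each layer.
The next lemma is a weak form of a result of \cite{KKOP2}, and we include the short proof.

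\begin{lemma}\label{leading}
Formula \eqref{crystal} defines an action of $\widetilde A$ on $\widehat B$.
If $P(\bb)$ is bar invariant and $g\in A$, then $T_gP(\bb)-P(T_g\bb)$ is a $\Z[v]$-linear combination of elements $P(\bb')$ with $|\bb'|<|T_g\bb|$.
\end{lemma}

\begin{proof}
Let $L=\bigoplus_\bb\Z[v]P(\bb)$.
The automorphism $T_i$ sends the ordered $\circ$-product of the $(x_i^{n_k}\circ G(b'_k))[k]$ to the ordered $\circ$-product of the $(G(\tau_ib'_k)\circ x_i^{n_{k-1}})[k]$, and no reordering is needed to see this.
By (B3), $T_iL=L$ and $T_iP(\bb)\equiv P(T_i\bb)$ modulo $vL$.
This proves the first assertion.

Write $T_gP(\bb)=\sum c_{\bb'}P(\bb')$.
Then $c_{\bb'}\in\Z[v]$, and $c_{\bb'}(0)$ is $1$ for $\bb'=T_g\bb$ and $0$ otherwise.
Take $\bb'$ with $c_{\bb'}\ne0$ and $|\bb'|$ maximal.
Bar invariance gives $c_{\bb'}(v)=c_{\bb'}(v^{-1})$, so $c_{\bb'}$ is constant.
Therefore $\bb'=T_g\bb$ and $c_{\bb'}=1$.
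\end{proof}

Let $\hf_\cO$ be the $\cO$-span of the $P(\bb)$, and define an $\cO$-linear map
\[
\pi:\hf_\cO\to R\otimes R,\qquad\cdots y_1[1]\,y_0[0]\,y_{-1}[-1]\cdots\ \longmapsto\ \prod_{k\text{ odd}}y_k\otimes\prod_{k\text{ even}}y_k .
\]
Since $R$ is a domain, $\pi(P(\bb))$ is nonzero, and it is homogeneous of degree $|\bb|$.
Let $\cM_\cO$ be the image of $\iota_-(\ff_\cO)\iota_+(\ff_\cO)$ in $\cM$.
Then $\cM_\cO/(v-1)\cM_\cO=R\otimes R$ as well.
This is a classical limit of the kind considered in \cite{DKP}.

\begin{lemma}\label{limit}
The action of $\widetilde A$ on $\cM$ preserves $\cM_\cO$, and $\pi$ is equivariant for the induced action on $R\otimes R$.
\end{lemma}

\begin{proof}
For $y\in\ff_\cO$ we have
\[
e_i\,\iota_-(y)-\iota_-(y)\,e_i=(q^{-1}-q)\big(\iota_-(\partial y)K_i-K_i^{-1}\iota_-(\partial'y)\big),
\]
where $\partial,\partial'$ are the skew derivations of (B1) \cite[3.1.6]{Lusz1}.
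Also, $K_i$ acts on each weight space of $\cM$ by a power of $q$.
So left multiplication by $e_i$, $\iota_-(y)$ and $K_i^{\pm1}$ preserves $\cM_\cO$, and induces on $R\otimes R$ multiplication by $1\otimes x_i$, $y\otimes1$ and $1$ respectively.

By (B3), $\cM_\cO$ is spanned by the elements $f_i^m\iota_-(y)e_i^n\iota_+(y')$ with $y,y'\in\ff'_i\cap\ff_\cO$.
By \eqref{lusztig}, $T_i$ sends such an element to
\[
(qe_iK_i)^m\,\iota_-(\tau_iy)\,(q^{-1}K_i^{-1}f_i)^n\,\iota_+(\tau_iy').
\]
Hence $T_i\cM_\cO\subset\cM_\cO$, and the induced map on $R\otimes R$ is
\[
x_i^my\otimes x_i^ny'\longmapsto x_i^n\,\tau_i(y)\otimes x_i^m\,\tau_i(y').
\]
This map is injective by (B2) and (B3), which forces $T_i^{-1}\cM_\cO\subset\cM_\cO$.
On $\hf_\cO$, the operator $T_i$ moves each power of $x_i$ to a layer of the opposite parity and applies the homomorphism $\tau_i$ to the remaining factors.
So $\pi T_i=T_i\pi$.
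\end{proof}

\medskip
{\bf The highest layer.}
We have to show that $A$ acts faithfully on $\widehat B$.
By a \emph{module} we now mean a finite dimensional nilpotent representation, supported on $J$, of the preprojective algebra of $\widetilde\Gamma$ over $\C$.
The simple modules are denoted by $\sS_i$.
At a vertex $i$, a module $N$ has structure maps
\[
N_i\xrightarrow{\ \out\ }\widetilde N_i=\bigoplus_{j\sim i}N_j\xrightarrow{\ \inn\ }N_i,\qquad\inn\circ\out=0 .
\]
We say that $N$ has \emph{no $i$-socle} if $\out$ is injective, that is, $\Hom(\sS_i,N)=0$, and \emph{no $i$-head} if $\inn$ is surjective.
The reflection functor $\Sigma_i$ replaces $N_i$ by $\ker(\inn)$, with the inclusion as outgoing map and $\out\circ\inn$ as incoming map.
Thus $\Sigma_iN$ has no $i$-socle.
We use the following facts; see \cite{KasSai}, \cite{BauKam} and, for arbitrary graphs, \cite{Bauma,BKT}.
\begin{itemize}
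\item[(M1)]
The $\Sigma_i$ are left exact and satisfy the braid relations.
If $N$ has no $i$-head, then $\Hom(N,N')\cong\Hom(\Sigma_iN,\Sigma_iN')$ for every $N'$.
\item[(M2)]
The set $B$ indexes the irreducible components of the varieties of nilpotent representations, in such a way that a general representation $N$ in the component $b$ has the following properties.
Its dimension vector is $\wt G(b)$.
If $b=\langle n,b'\rangle_i$, then $n=\dim\Hom(\sS_i,N)$.
If $b=\langle\tau_ib',n\rangle_i$, then $\Sigma_iN$ is general in the component $b'$.
\end{itemize}
Here ``general'' means outside a suitable countable union of proper closed subsets, so the last property can be iterated.
For $s\in S$, set $\Sigma_s=\prod_{i\in J_s}\Sigma_i$, and say that $N$ has no $s$-socle (or no $s$-head) if this holds at every $i\in J_s$.
For $a=\sigma_{s_1}\cdots\sigma_{s_r}\in A^+$ set $\Sigma_a=\Sigma_{s_r}\cdots\Sigma_{s_1}$.
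We use the same notation for positive words in the $\sigma_i$, $i\in J$.

The next lemma is a form of the divisibility test of Brav and Thomas \cite{BraTho}.

\begin{lemma}\label{test}
Let $D=\bigoplus_{i\in J}\sS_i$ and $a\in A^+$.
If $\sigma_s$ does not right-divide $a$, then $\sS_j$ embeds in $\Sigma_aD$ for every $j\in J_s$.
\end{lemma}

\begin{proof}
By Lemma \ref{unfold}, it suffices to show that $\sS_j$ embeds in $\Sigma_cD$ whenever $c$ is a product of generators $\sigma_i$, $i\in J$, which is not right-divisible by $\sigma_j$.
We use induction on the length of $c$, the case $c=1$ being clear.
Let $\sigma_i$ right-divide $c$, and write $c=c''c'$ with $c'$ a word in $\sigma_i,\sigma_j$ of maximal length.
By induction $\sS_i\oplus\sS_j$ embeds in $\Sigma_{c''}D$, so $N=\Sigma_{c'}(\sS_i\oplus\sS_j)$ embeds in $\Sigma_cD$.

If $i\not\sim j$, then $c'$ is a power of $\sigma_i$ and $N=\sS_j$.
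If $i\sim j$, then $c'$ contains neither $\sigma_i\sigma_j\sigma_i$ nor $\sigma_j\sigma_i\sigma_j$, since otherwise $\sigma_j$ would right-divide it.
Let $\sS_{ij}$ be the $2$-dimensional module with head $\sS_i$ and socle $\sS_j$.
Then
\[
\Sigma_i\sS_i=0,\qquad\Sigma_i\sS_j=\Sigma_i\sS_{ij}=\sS_{ij},\qquad\Sigma_i\sS_{ji}=\sS_j,
\]
and the same holds with $i,j$ exchanged.
Starting from $\sS_i\oplus\sS_j$, we can therefore reach $0$ only after three consecutive alternating letters.
So $N\ne0$.
As $N$ is supported on $\{i,j\}$ and has no $i$-socle, it contains $\sS_j$.
\end{proof}

Let $\bb^i\in\widehat B$ be defined by $P(\bb^i)=x_i[0]$.
For $n\in\Z$ set
\[
Z_n=\{z\in A\mid (T_z\bb^i)_k\text{ is trivial for all }k>n\text{ and all }i\in J\}.
\]
Fix $n$ and write $Z=Z_n$.
For $z\in A$, let $N(z)$ be a direct sum, over $i\in J$, of general modules in the components $(T_z\bb^i)_n$.
With $\pr$ as in the proof of Lemma \ref{unfold}, set
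\[
\beta(z)=\sum_s\beta_s(z)\alpha_s=\pr(\dim N(z)).
\]
The following properties come directly from \eqref{crystal} and (M2).
\begin{itemize}
\item[(Z1)] If $z'\in A_Xz$, then $\beta_t(z')=\beta_t(z)$ for all $t\notin X$.
\item[(Z2)] If $z\in Z$ and $a\in A^+$, then $a^{-1}z\in Z$, and we may take $N(a^{-1}z)=\Sigma_aN(z)$.
\item[(Z3)] If $z\in Z$, then $\sigma_sz\in Z$ if and only if $N(z)$ has no $s$-socle.
\end{itemize}

\medskip
{\bf Spherical cosets.}
Fix a spherical subset $X$.
Let $\E$ be the Euclidean space spanned by the $\alpha_s$, $s\in X$, and let
\[
C=\{\xi\in\E\mid(\xi,\alpha_s)\ge0\text{ for all }s\in X\}.
\]
For a module $N$, let $\delta(N)$ be the orthogonal projection of $\pr(\dim N)$ to $\E$.
An \emph{$X$-submodule} of $N$ is a submodule $N'$ such that $N/N'$ is supported on $J_X$.
Let $\Pol(N)$ be the convex hull of the points $\delta(N')$, where $N'$ runs over the $X$-submodules, and let
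\[
h_N(\theta)=\max\{(x,\theta)\mid x\in\Pol(N)\},\qquad\theta\in\E .
\]
These polytopes are projections of faces of the Harder--Narasimhan polytopes of \cite{BKT}, and Part (1) of the next lemma is essentially in \cite{BauKam,BKT}.

\begin{lemma}\label{polytope}
Let $s\in X$ and $\theta\in\E$.
For a submodule $N'$ of $N$, let $N'_-$ be the smallest submodule which agrees with $N'$ outside $J_s$.
\begin{enumerate}
\item
If $(\theta,\alpha_s)\le0$, then $h_N(\theta)=h_{\Sigma_sN}(s\theta)$.
If $(\theta,\alpha_s)<0$, then the $X$-submodules $N'\subset N$ which maximize $\theta$ have no $s$-head and satisfy $\delta(\Sigma_sN')=s\delta(N')$, and $\Sigma_s$ is an isomorphism from their poset onto the poset of $X$-submodules of $\Sigma_sN$ which maximize $s\theta$.
\item
Suppose that $N$ has no $s$-socle.
Then $\delta(N'_-)\in s\delta(N')-\R_{\ge0}\alpha_s$ for every submodule $N'$.
Hence $h_N(\theta)\le h_N(s\theta)$ whenever $(\theta,\alpha_s)\ge0$.
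\end{enumerate}
\end{lemma}

\begin{proof}
A family of subspaces $M_j\subset N_j$, $j\notin J_s$, extends to a submodule of $N$ if and only if it is stable under the arrows which avoid $J_s$ and each $\widetilde M_i$, $i\in J_s$, is stable under $\out\circ\inn$.
The endomorphism $\out\circ\inn$ of $\widetilde N_i$ is the same for $N$ and for $\Sigma_sN$, so the same families occur for both modules.
The smallest extension $M$ in $N$ has $M_i=\inn(\widetilde M_i)$, and it has no $s$-head.
The largest extension in $\Sigma_sN$ has $i$-th component $\ker(\inn)\cap\widetilde M_i$, and it is equal to $\Sigma_sM$.
The dimensions of these two spaces add up to $\dim\widetilde M_i$, so $\delta(\Sigma_sM)=s\delta(M)$.
If $(\theta,\alpha_s)\le0$, then $\theta$ attains its maximum on a smallest extension and $s\theta$ on a largest one.
If the inequality is strict, the maxima are attained only on such extensions.
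This proves (1).

In (2), the map $\out$ embeds $N'_i$ in $\ker(\inn)\cap\widetilde N'_i$.
Hence $\dim(N'_-)_i\le\dim\widetilde N'_i-\dim N'_i$, which is the first assertion.
It gives $(\delta(N'_-),s\theta)\ge(\delta(N'),\theta)$ when $(\theta,\alpha_s)\ge0$.
\end{proof}

For $\xi\in C$ we have $h_N(\xi)=(\delta(N),\xi)$.
By Part (1) and induction on the length of $w$,
\begin{equation}\label{support}
h_N(w\xi)=(\delta(\Sigma_{\sigma_w}N),\xi)\qquad(w\in W_X,\ \xi\in C).
\end{equation}

\begin{lemma}\label{join}
If $u,u'\in Z$ lie in the same coset $A_Xu$, then their join $u\vee u'$ lies in $Z$.
\end{lemma}

\begin{proof}
Suppose first that $z,\sigma_sz,\sigma_tz\in Z$, where $s,t\in X$.
We show by induction on length that $\sigma_wz\in Z$ for all $w\in W_{\{s,t\}}$.
Assume that $y=\sigma_wz\in Z$, that $r\in\{s,t\}$, that $rw$ is longer than $w$, and that $\sigma_ry\notin Z$.
By (Z3), some $\sS_j$ with $j\in J_r$ embeds in $N(y)$.
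By (Z2), $\Sigma_{\sigma_w}\sS_j$ embeds in $N(z)$.
This submodule is supported on $J_s\cup J_t$.
It is nonzero by \eqref{support}, because $(\alpha_r,w\xi)>0$ for $\xi$ in the interior of $C$.
But $N(z)$ has neither $s$-socle nor $t$-socle, a contradiction.
Taking for $w$ the longest element, we get $\sigma_sz\vee\sigma_tz\in Z$.

In general, take a common lower bound $z$ of $u,u'$ and use induction on the length of $(u\vee u')z^{-1}$.
We may assume that $\sigma_sz\le u$ and $\sigma_tz\le u'$ for some $s,t\in X$.
Then $y=\sigma_sz\vee\sigma_tz$ lies in $Z$.
The induction hypothesis with lower bound $\sigma_sz$ gives $u\vee y\in Z$.
With lower bound $\sigma_tz$ it then gives $u\vee u'=(u\vee y)\vee u'\in Z$.
\end{proof}

We shall use two spaces glued from copies of a convex polyhedron, called \emph{chambers}.
A \emph{chain} is a finite sequence of points in which any two consecutive points lie in a common chamber.
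A subset is \emph{linked} if any two of its points are joined by a chain of points of that subset.

Fix a coset $A_Xz$.
For $\xi\in C$ set $X_\xi=\{s\in X\mid(\xi,\alpha_s)=0\}$.
Let $\cY$ be the quotient of $(Z\cap A_Xz)\times C$ in which $(u,\xi)$ and $(u',\xi)$ are identified when $u'\in A_{X_\xi}u$.
By (Z1), the formula $\psi[u,\xi]=(\beta(u),\xi)$ defines a function on $\cY$.

\begin{proposition}\label{local}
\begin{enumerate}
\item The set $\{\psi<0\}$ is linked.
\item If $\psi(y)=0$ and $\psi\ge0$ on all chambers containing $y$, then $\psi\ge0$ on $\cY$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $u\in Z\cap A_Xz$, define $\Phi_u:\E\to\cY$ by $\Phi_u(w\xi)=[\sigma_w^{-1}u,\xi]$, where $w\in W_X$ and $\xi\in C$.
This does not depend on the choice of $w$ in $wW_{X_\xi}$.
By (Z2) and \eqref{support}, $\psi\circ\Phi_u=h_{N(u)}$.
This function is convex, so the set $O_u=\Phi_u(\{h_{N(u)}<0\})$ is linked.
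It contains all points of the chamber $u$ at which $\psi<0$.

Suppose that $O_u\ne\emptyset$ and $\sigma_su\in Z$, where $s\in X$.
By (Z3) and Lemma \ref{polytope}(2), there is a $\theta$ with $h_{N(u)}(\theta)<0$ and $(\theta,\alpha_s)\ge0$.
We can write $\theta=w\xi$ with $sw$ longer than $w$, and then $\Phi_u(\theta)=\Phi_{\sigma_su}(s\theta)$.
So $O_u$ meets $O_{\sigma_su}$.
By induction, if $u\le z_0\in Z$, then each point of $O_u$ is joined to $O_{z_0}$ by a chain in $\{\psi<0\}$.
Together with Lemma \ref{join}, this proves (1).

For (2), write $y=[u,\xi]$ and suppose that $O_{u'}\ne\emptyset$ for some $u'$.
Set $z_0=u\vee u'\in Z$.
Then $O_{z_0}\neq\emptyset$, so $0\notin\Pol(N(z_0))$.
Replace $u$ by a maximal element of $A_{X_\xi}^+u$ below $z_0$, which does not change $y$, and write $u=a^{-1}z_0$ with $a\in A_X^+$.
Then no $\sigma_t$ with $t\in X_\xi$ right-divides $a$.

If $0\in\Pol(N)$, call an $X$-submodule $N'$ \emph{central} when $\delta(N')$ lies in the smallest face of $\Pol(N)$ containing $0$.
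Call a pair of modules $(N,D')$ \emph{blocked} if $0\in\Pol(N)$ and $\Hom(N''/N',D')\ne0$ for all central $N'\subsetneq N''$.
The two claims below imply that $(N(z_0),D)$ is blocked, which is a contradiction.

{\bf Claim 1.}
{\it The pair $(\Sigma_aN(z_0),\Sigma_aD)$ is blocked.}

{\it Proof of Claim 1.}
Set $N=\Sigma_aN(z_0)=N(u)$.
By hypothesis, the convex function $h_N=\psi\circ\Phi_u$ vanishes at $\xi$ and is nonnegative near $\xi$.
So $h_N\ge0$, which means that $0\in\Pol(N)$.
Moreover $0$ lies in the face on which $\xi$ is maximal.
Thus a central submodule $N'$ satisfies $(\delta(N'),\xi)=(\delta(N),\xi)$, and $N/N'$ is supported on $J_{X_\xi}$.
So, for central $N'\subsetneq N''$, the module $N''/N'$ has a quotient $\sS_j$ with $j\in J_{X_\xi}$.
This quotient embeds in $\Sigma_aD$ by Lemma \ref{test}.

{\bf Claim 2.}
{\it Let $s\in X$. If $(\Sigma_sN,\Sigma_sD')$ is blocked, then so is $(N,D')$.}

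{\it Proof of Claim 2.}
Set $M=\Sigma_sN$.
We first show that $\varepsilon\alpha_s\notin\Pol(M)$ for $\varepsilon>0$.
Otherwise, write $\varepsilon\alpha_s=\sum_kc_k\delta(M^k)$ as a convex combination with all $c_k>0$.
By Lemma \ref{polytope}(2), $\sum_kc_k\delta(M^k_-)$ is a negative multiple of $\alpha_s$.
Since $0$ lies strictly between these two points, all the $M^k$ and $M^k_-$ are central.
Also $M^k\ne M^k_-$ for some $k$.
But $M^k/M^k_-$ is supported on $J_s$ and $\Sigma_sD'$ has no $s$-socle, so there is no nonzero map from the first to the second.
This contradicts the hypothesis.

Thus $\alpha_s$ is not in the polyhedral cone generated by $\Pol(M)$.
So we can choose $\theta$ in the relative interior of the polar cone with $(\theta,\alpha_s)>0$.
The face $\mathcal F$ of $\Pol(M)$ on which $\theta$ is maximal is then the smallest face containing $0$.
Apply Lemma \ref{polytope}(1) to $N$ and $s\theta$.
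It shows that $s\mathcal F$ is a face of $\Pol(N)$, and this face contains $0$ in its relative interior.
It also shows that the central submodules of $N$ have no $s$-head and correspond under $\Sigma_s$ to those of $M$.

Let $N'\subsetneq N''$ be central.
Since $N'$ has no $s$-head, the snake lemma for the maps $\inn$ gives $\Sigma_s(N''/N')=\Sigma_sN''/\Sigma_sN'$.
Since $N''/N'$ has no $s$-head, (M1) gives
\[
\Hom(N''/N',D')\cong\Hom(\Sigma_sN''/\Sigma_sN',\Sigma_sD')\ne0 .\qedhere
\]
\end{proof}

\medskip
{\bf Lowering the highest layer.}
A \emph{path} in $A$ is a finite sequence in which each term is obtained from the previous one by left multiplication by some $\sigma_s^{\pm1}$.

\begin{proposition}\label{connected}
For every $n$, any two elements of $Z_n$ are joined by a path in $Z_n$.
\end{proposition}

\begin{proof}
Every path lies in $Z_n$ for $n$ large enough.
So it suffices to show that two elements $z',z''\in Z_{n-1}$ which are joined in $Z=Z_n$ are joined in $Z_{n-1}$.

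Consider the polyhedron
\[
\K=\Big\{c=\sum_sc_s\alpha_s\ \Big|\ c_s\ge0\text{ and }(c,\alpha_s)\le1\text{ for all }s\in S\Big\},
\]
and set $X(c)=\{s\mid(c,\alpha_s)=1\}$.
The Gram matrix of $X(c)$ has nonpositive off-diagonal entries, and it sends the nonnegative vector $(c_s)_{s\in X(c)}$ to a positive vector.
Hence $c_s>0$ for $s\in X(c)$, and the matrix is positive definite by the Perron--Frobenius theorem.
So $X(c)$ is spherical.

Let $\cX$ be the quotient of $Z\times\K$ in which $(u,c)$ and $(u',c)$ are identified when $u'\in A_{X(c)}u$.
By (Z1),
\[
H[u,c]=\sum_s\beta_s(u)\big(1-(c,\alpha_s)\big)
\]
defines a function on $\cX$.
It is nonnegative, and affine on each chamber.
For $p\in\cX$, let $\cD(p)$ be the set of points $p'$ which share a chamber with $p$ and satisfy $H(p')<H(p)$.

Let $p=[z,c]$, and use the notation $\E,C,\cY,\psi$ for $X=X(c)$ and the coset $A_Xz$.
The chambers containing $p$ are indexed by $Z\cap A_Xz$.
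The tangent cone of $\K$ at $c$ is $-C+C'$, where $C'$ is the set of $\eta\in\E^\perp$ such that $\eta_s\ge0$ whenever $c_s=0$.
By (Z1), the linear form $\ell(\eta)=-(\beta(u),\eta)$ on $\E^\perp$ is the same for all $u\in A_Xz$.
Therefore
\begin{equation}\label{germ}
H[u,c-\xi+\eta]=H(p)+\psi[u,\xi]+\ell(\eta).
\end{equation}

{\bf Claim 1.}
{\it The set $\cD(p)$ is linked.}

{\it Proof of Claim 1.}
A chain in $\cY\times C'$ gives a chain in $\cX$ after multiplication by a small positive scalar.
So it is enough to show that $\{\psi+\ell<0\}$ is linked in $\cY\times C'$.
If $\ell(\eta_0)<0$ for some $\eta_0\in C'$, then the point with $\xi=0$ and $\eta=\eta_0$ lies in this set and in every chamber.
Otherwise each point $(y,\eta)$ of the set shares a chamber with $(y,0)$, where $\psi(y)<0$, and we apply Proposition \ref{local}(1).

{\bf Claim 2.}
{\it If $p,p'$ share a chamber, $H(p)=H(p')$ and $\cD(p)\ne\emptyset$, then $\cD(p)\cap\cD(p')\ne\emptyset$.}

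{\it Proof of Claim 2.}
Write $p=[z,c]$ and $p'=[z,c']$, and let $p''=[z,c-\xi+\eta]$ be their midpoint.
Then $X(c-\xi+\eta)=X(c)\cap X(c')=X_\xi$, so $\cD(p'')\subset\cD(p)\cap\cD(p')$.
Suppose that $\cD(p'')=\emptyset$.
By \eqref{germ} and homogeneity, $\ell\ge0$ on $C'$, and $\psi\ge0$ on each chamber of $\cY$ containing $[z,\xi]$.
Since $\psi[z,\xi]+\ell(\eta)=0$, we also have $\psi[z,\xi]=0$.
By Proposition \ref{local}(2), $\psi\ge0$ on $\cY$.
So $\cD(p)=\emptyset$, a contradiction.

{\bf Claim 3.}
{\it The points $[z',0]$ and $[z'',0]$ are joined by a chain on which $H=0$.}

{\it Proof of Claim 3.}
The function $H$ vanishes at both points.
They are joined by some chain, because the chambers $u$ and $\sigma_su$ share the point $[u,\alpha_s/2]$.
Call $[u,c]$ a \emph{vertex} if $c$ is a vertex of $\K$.
Given any point $[u,c]$, the smallest face of $\K$ containing $c$ contains no line, and $H[u,\cdot]$ is bounded below on it.
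So $H[u,\cdot]$ attains its minimum on this face at a vertex, and this vertex lies in every chamber containing $[u,c]$.
Thus each point of a chain can be replaced by a vertex without increasing $H$.

The values of $H$ at vertices lie in a finitely generated submonoid of $\R_{\ge0}$, which is well ordered.
So there is a chain of vertices $p_0,\dots,p_r$ from $[z',0]$ to $[z'',0]$ for which $h=\max_k H(p_k)$ is as small as possible.
Suppose that $h>0$, and let $p_k,\dots,p_l$ be a maximal run of consecutive points with $H=h$.
Then $p_{k-1}\in\cD(p_k)$ and $p_{l+1}\in\cD(p_l)$.
By Claims 1 and 2, the points $p_{k-1}$ and $p_{l+1}$ are joined by a chain in $\cD(p_k)\cup\dots\cup\cD(p_l)$.
Doing this for each run and passing to vertices, we obtain a chain of vertices on which $H<h$, a contradiction.

\smallskip
We can now finish the proof.
For $p=[z,c]$ set $Z(p)=Z_{n-1}\cap A_{X(c)}z$.
This is a lower set in a lattice, so any two of its elements are joined by a path inside it.
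Let $p=[z,c]$ and $p'=[z,c']$ be consecutive points of the chain of Claim 3.
Since $H(p)=H(p')=0$, the vector $\beta(z)$ is supported on $X=X(c)\cap X(c')$.
Let $w$ be the longest element of $W_X$, and let $\xi$ be in the interior of the cone $C$ attached to this $X$.
By \eqref{support},
\[
(\beta(\sigma_w^{-1}z),\xi)=h_{N(z)}(w\xi)\le0 .
\]
As $\beta(\sigma_w^{-1}z)$ is nonnegative and supported on $X$, it vanishes.
Hence $\sigma_w^{-1}z\in Z(p)\cap Z(p')$.
It follows that $z'$ and $z''$ are joined in $Z_{n-1}$.
\end{proof}

\begin{corollary}\label{faithful}
If $g\in A$ and $T_g\bb^i=\bb^i$ for all $i\in J$, then $g=1$.
\end{corollary}

\begin{proof}
Take $n=0$, so that $1\in Z_0$ and $N(1)=D$.
Let $a\in A^+$ and suppose that $\sigma_sa^{-1}\in Z_0$.
By (Z2) and (Z3), $\Sigma_aD$ has no $s$-socle, so $\sigma_s$ right-divides $a$ by Lemma \ref{test}.
Hence a path in $Z_0$ starting at $1$ consists of inverses of positive elements.
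By Proposition \ref{connected}, so does $Z_0$.
Now both $g$ and $g^{-1}$ lie in $Z_0$.
So $g$ is positive and has exponent sum $0$, that is, $g=1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{reps} and \ref{main}]
Let $g\in A$ lie in the kernel of every $\rho_d$, so that $T_g$ is the identity on $V^0$.
Fix $i\in I$ and set $y=x_i[3]\circ x_i[0]$.

{\bf Claim 1.}
{\it We have $\pi(T_gy)=x_i\otimes x_i$.}

{\it Proof of Claim 1.}
The element $u=f_ie_i\in U$ preserves $V^0$.
So, for $x\in V^0$,
\[
T_g(u)x=T_g(u)T_g(x)=T_g(ux)=ux .
\]
By Lemma \ref{vertex}, $T_g(u)=u$ in $\cM$.
The class of $u$ in $R\otimes R$ is $x_i\otimes x_i=\pi(y)$, and we conclude by Lemma \ref{limit}.

{\bf Claim 2.}
{\it There is a $k_i\in\Z$ such that $T_g(x_i[0])=x_i[k_i]$.}

{\it Proof of Claim 2.}
We have $y=P(\bb)$ for some $\bb\in\widehat B$, and $y$ is bar invariant by \eqref{boson}.
By Lemma \ref{leading}, the component of highest degree of $\pi(T_gy)$ is the nonzero element $\pi(P(T_g\bb))$.
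So Claim 1 shows that $T_gy$ has degree $2$.

On the other hand, $T_gy=T_g(x_i[3])\circ T_g(x_i[0])$.
By Lemma \ref{leading}, each of the two factors has a single basis element as its leading term, of degree $|T_g\bb^i|$.
Up to a power of $v$ and terms of lower degree, basis elements multiply layer by layer, and $\ff$ has no zero divisors.
Hence $T_gy$ has degree $2|T_g\bb^i|$, and $|T_g\bb^i|=1$.
Since $T_g(x_i[0])$ is homogeneous for the weight grading, it is equal to a generator $x_j[k]$.
Then $T_gy=x_j[k+3]\circ x_j[k]$, and Claim 1 gives $j=i$.

{\bf Claim 3.}
{\it We have $k_i=0$ for all $i\in I$.}

{\it Proof of Claim 3.}
Let $i\sim j$.
The elements $x_i[0]$ and $x_j[0]$ do not commute up to a scalar, whereas $x_i[k]$ and $x_j[l]$ do when $k\ne l$.
As $T_g$ is an automorphism, $k_i=k_j$.
The operators $T_j$ with $j\in J$ do not change the coefficient of $\alpha_o$ in any layer, so $k_o=0$.
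The claim follows because $\widetilde\Gamma$ is connected.

\smallskip
By Claims 2 and 3 and Lemma \ref{leading}, $T_g\bb^i=\bb^i$ for all $i$.
So $g=1$ by Corollary \ref{faithful}, which proves Theorem \ref{reps}.
Each $\rho_d(A)$ is a finitely generated linear group, hence residually finite \cite{Malcev}, and Theorem \ref{main} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A finitely generated residually finite group is Hopfian \cite{Malcev} and has a residually finite automorphism group \cite{Baums}.

For the first assertion it suffices to treat $A_X$, where $X\subset S$.
The amalgam $A'=A*_{A_X}A$ is an Artin group: its Coxeter matrix is obtained by doubling $S\setminus X$ and putting $\infty$ between the two copies.
Let $j_1,j_2:A\to A'$ be the two inclusions, and let $g\in A\setminus A_X$.
Then $j_1(g)\ne j_2(g)$.
By Theorem \ref{main}, there is a homomorphism $\chi$ from $A'$ to a finite group with $\chi j_1(g)\ne\chi j_2(g)$.
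The subgroup of $A$ on which $\chi j_1$ and $\chi j_2$ agree has finite index, contains $A_X$, and does not contain $g$.
\end{proof}

\end{document}
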